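\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\leg}{\Lambda}
\newcommand{\hL}{\widehat{L}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Existence of Generating Families]{The Existence of Generating Families for Lagrangian Cobordisms and Legendrian Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Generating families obstruct only those Lagrangian cobordisms that have generating families. We determine which cobordisms these are. In the symplectization of a $1$-jet bundle, a linear-at-infinity generating family for the negative end of an embedded exact Lagrangian cobordism extends over the cobordism if and only if a relative stable Gauss map is null-homotopic. In particular, generating families persist under all Lagrangian concordances, in every dimension. A conjecture of Sabloff and Traynor, which identifies the cobordisms having generating families, is true for Legendrian knots and false for Legendrians of dimension at least three. For the Legendrians themselves, no comparable criterion is possible: for each $n\geq 3$, no algorithm decides whether a Legendrian sphere in $\rr^{2n+1}$ has a linear-at-infinity generating family. The first result is proved by doubling the cobordism and separating the two copies, and the second by encoding Diophantine equations in a front.
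\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Questions}

The usefulness of generating families rests on existence theorems. Sikorav \cite{sikorav} showed that a Lagrangian keeps its generating family under Hamiltonian isotopy, and Chekanov \cite{chekanov} did the same for Legendrian isotopy. Sabloff and Traynor \cite{st} extended the theory to Lagrangian cobordisms, obtaining a long exact sequence that relates the topology of a cobordism to the generating family cohomology of its ends. Here, however, existence is a hypothesis. Their obstructions, and later refinements such as \cite{tt}, say nothing about a cobordism that is not known to have a generating family. The first two problems left open in \cite{st} concern this hypothesis:

\begin{quote}
\textbf{Existence for Cobordisms:} Which exact Lagrangian cobordisms have generating families? Are they, as conjectured in \cite{st}, essentially the Maslov zero cobordisms between Legendrians that have augmentations?
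\end{quote}

\begin{quote}
\textbf{Existence for Legendrians:} A Legendrian knot has a linear-at-infinity generating family exactly when it has a graded normal ruling \cite{cp,fr}. Is there an algebraic or combinatorial test in higher dimensions?
\end{quote}

We answer the first question in all dimensions and the second for Legendrians of dimension at least three.

Several partial answers to the first question are known. Giroux \cite{giroux} and Latour \cite{latour} showed that a Lagrangian has a \emph{germ} of a generating family precisely when its stable Gauss map is null-homotopic, but a germ gives no control of sublevel sets. Bourgeois, Sabloff, and Traynor \cite{bst} built generating families for cobordisms assembled from isotopies and suitable handle attachments, but not all cobordisms are assembled in this way, even between fillable knots \cite{drg}. For closed exact Lagrangians in cotangent bundles, Abouzaid, Courte, Guillermou, and Kragh \cite{acgk} produced twisted generating functions of tube type. For a recent topological classification of generating functions, see Courte and Shende \cite{cs}.

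We borrow from \cite{acgk} the idea of doubling a Lagrangian and then pulling the two copies apart, which originates in Guillermou's work on sheaves \cite{guillermou}. Jin and Treumann \cite{jt} and Li \cite{li} have constructed sheaves from fillings and cobordisms, and Li's work is the closest analogue of our first theorem. A sheaf does not determine a generating family, however. The tasks here are to work relative to a prescribed function at the negative end and to recover a function that is linear at infinity.

\subsection{Main Results}

Let $M$ be a closed $n$-manifold or $\rr^n$, and give $J^1M$ the contact form $\alpha=dz-y\,dx$. A \textbf{Lagrangian cobordism} from $\leg_-$ to $\leg_+$ is a properly embedded Lagrangian $L$ in $(\rr\times J^1M,d(e^r\alpha))$, without closed components, that agrees outside a compact set with cylinders over the compact Legendrians $\leg_\pm$. We call $L$ \textbf{exact} if $e^r\alpha|_L$ has a primitive that vanishes on both ends. Remark~\ref{rem:exact} compares this with the usual convention.

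Identify the symplectization with $T^*(\rr_+\times M)$ by $\theta(r,x,y,z)=(e^r,x,z,e^ry)$. Following \cite{st}, we write
\[
(\leg_-,f_-)\prec_{(L,F)}(\leg_+,f_+)
\]
if $f_\pm$ are linear-at-infinity generating families for $\leg_\pm$, and $F(t,x,\eta)$ is a generating family for $\theta(L)$ that is linear at infinity for each $t$ and equals $tf_\pm$ on the two ends. Such a cobordism is \textbf{gf-compatible}, and it is necessarily exact.

A generating family $f_-$ determines a null-homotopy of the stable Gauss map $L\to U/O$ over the negative end. The obstruction to extending this null-homotopy is a class
\[
o(L,f_-)\in[L/\leg_-,U/O],
\]
defined in Section~\ref{sec:gauss}. It depends only on tangent planes. Our main theorem says that there is no other obstruction.

\begin{thm}\label{thm:extend}
Let $L$ be an exact Lagrangian cobordism from $\leg_-$ to $\leg_+$, and let $f_-$ be a linear-at-infinity generating family for $\leg_-$. There exist $F$, $f_+$, and a generating family $f_-'$ equivalent to $f_-$ with
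\[
(\leg_-,f'_-)\prec_{(L,F)}(\leg_+,f_+)
\]
if and only if $o(L,f_-)=0$. In particular, an exact Lagrangian filling is gf-compatible if and only if its stable Gauss map is null-homotopic.
\end{thm}

The obstruction group vanishes for a concordance, so Chekanov's theorem extends from isotopies to concordances. Write $GH^*$ for generating family cohomology with $\zz_2$ coefficients.

\begin{cor}\label{cor:concordance}
Suppose that there is a Lagrangian concordance from $\leg_-$ to $\leg_+$. For every linear-at-infinity generating family $f_-$ for $\leg_-$, there is a linear-at-infinity generating family $f_+$ for $\leg_+$ with $GH^*(f_-)\simeq GH^*(f_+)$.
\end{cor}

Thus the obstructions of \cite{st} apply to all concordances. Theorem~\ref{thm:extend} also settles the conjecture mentioned above.

\begin{cor}\label{cor:maslov}
Let $M=\rr^n$.
\begin{enumerate}
\item A connected exact Lagrangian cobordism between two Legendrian knots in $\rr^3$ is gf-compatible if and only if its Maslov class vanishes and its negative end has a graded augmentation. In that case, every linear-at-infinity generating family for the negative end extends, up to equivalence.
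\item If $n\leq 2$, every exact Lagrangian filling with vanishing Maslov class is gf-compatible.
\item For every $n\geq 3$, there is an exact, spin Lagrangian filling with vanishing Maslov class that has no generating family.
\end{enumerate}
\end{cor}

\subsection{Interactions with Decidability}

Theorem~\ref{thm:extend} needs a generating family at the negative end to get started. Rutherford and Sullivan \cite{rs} found Legendrian surfaces that have augmentations but no tame generating families, so the test for knots does not generalize directly. We show that, in dimensions three and higher, no test exists.

\begin{thm}\label{thm:diophantine}
Fix $n\geq3$. There is an algorithm that assigns to each polynomial $P\in\zz[x_1,\dots,x_m]$ a Legendrian sphere $\leg_P\subset J^1\rr^n$ such that $\leg_P$ has a linear-at-infinity generating family if and only if $P$ has a zero in $\zz^m$.
\end{thm}

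The algorithm describes the front of $\leg_P$ explicitly. Only the Legendrian isotopy class matters, so any finite encoding of fronts will do, such as piecewise algebraic approximation. Matiyasevich's negative solution of Hilbert's tenth problem \cite{matiyasevich} now gives:

\begin{cor}\label{cor:undecidable}
For each $n\geq 3$, no algorithm decides whether a Legendrian sphere in $\rr^{2n+1}$ has a linear-at-infinity generating family.
\end{cor}

Seidel's undecidability results in symplectic topology \cite{seidel} come from fundamental groups. Ours comes from arithmetic, by way of von Staudt's constructions, as in Mn\"ev's universality theorem \cite{mnev}. Incidence geometry was related to Legendrian surfaces by Casals and Zaslow \cite{cz}.

\subsection{Open Questions}

\begin{enumerate}
\item Does Corollary~\ref{cor:undecidable} hold for $n=2$? Our proof does not cover this case. It uses $n\geq3$ to embed an arbitrary graph in a ball and to know that a punctured ball is simply connected.
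\item We prove existence but not uniqueness. Are the extensions of $f_-$ classified by the null-homotopies of $o(L,f_-)$?
\item Is the existence of an exact Lagrangian filling of a Legendrian sphere decidable?
\end{enumerate}

\subsection{Plan of the Paper}

Section~\ref{sec:background} collects three tools for modifying generating families. In Section~\ref{sec:gauss}, we define the obstruction and construct a germ of a generating family when it vanishes. Theorem~\ref{thm:extend} is proved in Section~\ref{sec:extend}, and Theorem~\ref{thm:diophantine} in Section~\ref{sec:diophantine}. Section~\ref{sec:examples} derives the corollaries of Theorem~\ref{thm:extend}.

\section{Generating Family Background}\label{sec:background}

Let $B$ denote $M$ or $\rr\times M$. A function $f:B\times\rr^N\to\rr$ is a \textbf{generating family} for a Legendrian $\leg\subset J^1B$ if $\partial_\eta f$ is transverse to zero and the map $j_f=(x,\partial_xf,f)$ takes the fiber-critical set $\Sigma_f=\{\partial_\eta f=0\}$ diffeomorphically onto $\leg$. Two generating families are \textbf{equivalent}, written $f\sim f'$, if they become equal after fiber-preserving diffeomorphisms and stabilizations by non-degenerate quadratic forms. For a function $s$ on $B$, we let $\leg+s$ be the Legendrian obtained by adding the $1$-jet of $s$ to $\leg$.

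A function is \textbf{linear at infinity} if, in suitable linear coordinates, it equals $\eta_1+f^c$ with $f^c$ compactly supported. More generally, we call $f$ \textbf{standard} if
\[
f=\eta_1+q(x,\eta_2,\dots,\eta_N)+f^c,
\]
where $q$ is arbitrary and $f^c$ is compactly supported. The shear $\eta_1\mapsto\eta_1-q$ makes a standard function linear at infinity. In a path of standard functions, we require the terms $f^c$ to be supported in a single compact set.

Fix a smooth function $\beta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and satisfies $|\beta'|\leq2$.

\begin{lem}[Cutoff]\label{lem:cutoff}
Let $f=\eta_1+f^c$ be a linear-at-infinity generating family for $\leg$, and put $m=\sup|f^c|$. Let $p:\rr^K\to\rr$ and $\phi:\rr^K\to[0,1]$ be smooth, with $\phi$ compactly supported. Suppose that:
\begin{enumerate}
\item $|dp|>m|d\phi|$ wherever $d\phi\neq0$;
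\item $\supp\phi$ contains exactly one critical point $u_0$ of $p$, this point is non-degenerate with $p(u_0)=0$, and $\phi=1$ near $u_0$.
\end{enumerate}
Then $f[p,\phi]=\eta_1+p(u)+\phi(u)f^c$ is a standard generating family for $\leg$. If $p$ is a quadratic form centered at $u_0$, then $f[p,\phi]\sim f$.
\end{lem}

\begin{proof}
At a fiber-critical point, $dp+f^c\,d\phi=0$, so (1) forces $d\phi=0$ and $dp=0$. Outside $\supp\phi$, the $\eta_1$-derivative is $1$. Hence $u=u_0$, and near $u_0$ the function is $f+p$.

Now suppose that $p$ is quadratic, and set $g_\lambda=\eta_1+p+(\lambda+(1-\lambda)\phi)f^c$. The derivative $\partial_\lambda g_\lambda=(1-\phi)f^c$ is bounded, and $|\nabla_ug_\lambda|$ is bounded away from zero on its support. The vertical vector field $-(\partial_\lambda g_\lambda)\nabla_ug_\lambda/|\nabla_ug_\lambda|^2$ is therefore bounded. Its flow identifies $g_0=f[p,\phi]$ with the stabilization $g_1=f+p$.
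\end{proof}

The second lemma allows us to spread a path of generating families along the base.

\begin{lem}[Reparametrization]\label{lem:reparam}
Let $f_\lambda$ be a smooth path of generating families that all generate the same Legendrian $\leg$ over an open set $O\subset B$. For any smooth function $\lambda(x)$ on $O$, the function $f_{\lambda(x)}(x,\eta)$ generates $\leg$ over $O$.
\end{lem}

\begin{proof}
Over $O$, the maps $j_{f_\lambda}$ identify $\widetilde\Sigma=\{(\lambda,x,\eta):\partial_\eta f_\lambda=0\}$ with the product of an interval and $\leg$. The contact form pulls back to $(\partial_\lambda f_\lambda)\,d\lambda$ on $\widetilde\Sigma$. This pullback vanishes because $\leg$ is Legendrian, so $\partial_\lambda f_\lambda=0$ on $\widetilde\Sigma$. The equation $\lambda=\lambda(x)$ transversally cuts out a graph over $\leg$ in $\widetilde\Sigma$, and along this graph the new function has the same value and the same $x$-derivative as $f_\lambda$.
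\end{proof}

Finally, we need Chekanov's theorem \cite{chekanov}, in the form stated in \cite[\S3.2]{st}: \emph{if $B$ is closed, $\leg_\lambda$ is a Legendrian isotopy, and $f$ is a linear-at-infinity generating family for $\leg_0$, then there is a smooth path of generating families for $\leg_\lambda$ that starts at a stabilization of $f$ and is constant outside a compact set.} We restate it for standard functions.

\begin{prop}[Persistence]\label{prop:persist}
Let $\leg_\lambda$, $\lambda\in[0,1]$, be an isotopy of compact Legendrians in $J^1B$, and let $f=\eta_1+q+f^c$ be a standard generating family for $\leg_0$. There is a form $Q(u)=\sum\pm u_i^2$ such that, for every sufficiently large $R$, there is a path of standard generating families
\[
f_\lambda=\eta_1+q+Q+f_\lambda^c
\]
for $\leg_\lambda$ with $f_0^c=\beta(|u|/R)f^c$.
\end{prop}

\begin{proof}
By shearing, we may assume that $q=0$. Embed $B$ as an open subset of a closed manifold and extend $f$ by $\eta_1$. Chekanov's theorem gives a path $f+Q+k_\lambda$, where $k_0=0$ and the $k_\lambda$ have a common compact support. Replace $\lambda$ by $\lambda\chi(x)$, where $\chi$ is compactly supported in $B$ and equals $1$ near the projections of all the $\leg_\lambda$. This makes the support compact in $B$ and creates no fiber-critical points. Finally, multiply $f^c$ by $\beta(|u|/R)$. For large $R$, the $u$-derivative is non-zero wherever this changes the function.
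\end{proof}

\section{The Gauss Obstruction for Lagrangian Cobordisms}\label{sec:gauss}

\subsection{Cobordisms as Legendrians}

Let $L$ be an exact cobordism that is cylindrical for $r\leq r_-$ and for $r\geq r_+$, and let $h$ be the primitive of $e^r\alpha|_L$ that vanishes on the ends. From now until the end of Section~\ref{sec:extend}, let $B=\rr\times M$, and let $\rho$ denote the momentum dual to $r$. Define a Legendrian
\[
\hL=\bigl\{(r,x;\ \rho=e^{-r}h,\ y;\ z-e^{-r}h)\ :\ (r,x,y,z)\in L\bigr\}\subset J^1B .
\]
Over the ends, $\hL$ is the product of an interval with $\leg_\pm$, and $\rho=0$. The embeddedness of $L$ takes the following form:
\begin{equation}\label{eqn:embedded}
\text{a point of $\hL$ is determined by its coordinates $r$, $x$, $y$, and $z+\rho$.}
\end{equation}

Differentiating shows that $F(t,x,\eta)=t\widehat F(\log t,x,\eta)$ generates $\theta(L)$ and equals $tf_\pm$ on the ends if and only if $\widehat F$ generates $\hL$ and equals $f_\pm$ on the ends. We will therefore work with $\hL$.

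\begin{rem}\label{rem:exact}
One often asks only that $h$ vanish on the negative end, in which case it is locally constant on the positive end. These constants can be removed. Translate the cylinder over each component of $\leg_+$ in the $z$ direction by a compactly supported function $k(r)$. This changes the corresponding constant by $-\int e^rk\,dr$. If $k$ is supported at large $r$, any change can be achieved with $|k|$ as small as we like, so the cobordism stays embedded and has the same ends.
\end{rem}

\subsection{Definition of the Obstruction}

A \textbf{generating form} on a vector space $V$ is a quadratic form $q(v,\eta)$ on $V\oplus\rr^N$ such that the linear map $\partial_\eta q$ is onto. It generates the Lagrangian subspace
\[
\ell(q)=\{(v,\partial_vq):\partial_\eta q=0\}\subset V\oplus V^*.
\]
A form fails to be a generating form exactly when its kernel contains a non-zero vector $(0,\eta)$. Such forms make up a set of codimension at least $\dim V+1$.

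Put $X=\hL\cap\{r\leq r_++3\}$ and $Y=\hL\cap\{r\leq r_-\}$, and let $\pi:X\to B$ be the projection. The connection of a product metric on $B$ identifies the tangent spaces of $T^*B$ with $TB\oplus T^*B$. The tangent planes to the Lagrangian projection of $\hL$ then form a Lagrangian subbundle $\ell$ of $\pi^*(TB\oplus T^*B)$. At a fiber-critical point of a generating family, the Hessian is a generating form for the corresponding tangent plane.

Choose a bundle $W$ and a trivialization $\pi^*TB\oplus W=X\times\rr^k$, constant in $r$ on $Y$, with $k\gg n$. The Lagrangians $\ell\oplus W$ define the \textbf{stable Gauss map} $\gamma:X\to U(k)/O(k)$. Over $Y$, the Hessians of $f_-$, regarded as independent of $r$ and of $W$, give a family $q_Y$ of generating forms on $\rr^k$ with $\ell(q_Y)=\gamma$. By general position, $q_Y$ extends to a family $q'$ of generating forms over $X$, and the extension is unique up to homotopy relative to $Y$.

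\begin{defn}
The maps $\gamma$ and $\ell(q')$ agree on $Y$. The \textbf{Gauss obstruction} $o(L,f_-)$ is their difference in the group $[X/Y,U/O]=[L/\leg_-,U/O]$.
\end{defn}

Thus $o(L,f_-)=0$ exactly when $\gamma$ and $\ell(q')$ are homotopic relative to $Y$. Since $q'$ is null-homotopic by general position, the image of $o(L,f_-)$ in $[L,U/O]$ is the class of $\gamma$. If $\leg_-$ is empty, we take $f_-=\eta_1$, and the obstruction is simply this class.

\begin{lem}\label{lem:necessary}
The class $o(L,f_-)$ depends only on the equivalence class of $f_-$. It vanishes if $f_-$ extends to a generating family for $\hL$.
\end{lem}

\begin{proof}
For the second claim, take $q'$ to be the Hessian of the extension. For the first, note that the class does not change if $q_Y$ is stabilized, or is deformed through generating forms for $\gamma|_Y$. A fiber-preserving diffeomorphism composes $q_Y$ with a family of maps $(v,\eta)\mapsto(v,A\eta+Cv)$. Deform $C$ to zero and $A$ into $O(N)$, and stabilize by the positive definite form on $\rr^N$. We may then replace $A\oplus1$ by $A\oplus A^{-1}$ without changing the form, and $A\oplus A^{-1}$ is homotopic to the identity in $O(2N)$.
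\end{proof}

\subsection{Germs of Generating Families}

The next proposition is a relative version of the theorem of Giroux and Latour. It gives a function that generates $\hL$ but also has an uncontrolled set $J$ of other fiber-critical points.

\begin{prop}\label{prop:germ}
Suppose that $o(L,f_-)=0$. After decreasing $r_-$, there are a linear-at-infinity generating family $f\sim f_-$ and a function $F=\eta_1+F^c$ on $B\times\rr^N$ such that:
\begin{enumerate}
\item $F=f$ for $r\leq r_-$, and also outside a compact set;
\item over $\{r\leq r_++2\}$, the set $\{\partial_\eta F=0\}$ is the disjoint union of a closed set $\Sigma$ and a compact set $J\subset\{r>r_-\}$;
\item the germ of $F$ along $\Sigma$ generates $\hL$ over $\{r\leq r_++2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We first find the Hessians, then the critical set, and then the function.

\emph{The Hessians.} Cover a homotopy from $\ell(q')$ to $\gamma$, relative to $Y$, by a path of unitary matrices. This gives $\gamma=g_j\cdots g_1\ell(q')$, where each $g_i:X\to U(k)$ is close to the identity and equals the identity on $Y$.

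A symplectic matrix $g$ near the identity is described by a quadratic form $S$, with $S=0$ when $g$ is the identity: we have $g(v,p)=(\bar v,\bar p)$ exactly when $v=\bar v+\partial_pS(\bar v,p)$ and $\bar p=p+\partial_{\bar v}S(\bar v,p)$. If $q$ is a generating form, then
\[
q(v,\eta)+\langle p,\bar v-v\rangle+S(\bar v,p)
\]
is a generating form for $g\,\ell(q)$, with base variable $\bar v$ and fiber variables $\eta,v,p$. Write $v=\bar v+\xi$ and $q(\bar v+\xi,\eta)=q(\bar v,\eta)+\langle\xi,\kappa\rangle$, where $\kappa$ is linear in $(\bar v,\xi,\eta)$. In the fiber variables $\eta$, $\xi$, and $p'=\kappa-p$, the form becomes
\[
q(\bar v,\eta)+\langle\xi,p'\rangle+S(\bar v,\kappa-p'),
\]
which is a stabilization of $q$ wherever $S=0$.

Applying this $j$ times yields generating forms for $\gamma=\ell\oplus W$. Their fiber-critical subspaces project onto $W$, so we may set the $W$ variables to zero. The result is a family $q$ of generating forms for $\ell$ that agrees over $Y$ with the Hessian of a stabilization of $f_-$.

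\emph{The critical set.} The fiber-critical subspace of $q$ is the image of an injective bundle map $\mu=(d\pi,\mu_1):TX\to TB\oplus\rr^{N_1}$, which lifts the identification $TX\simeq\ell$. Choose $e_1:X\to\rr^{N_1}$ to agree on $Y$ with the fiber coordinate of the critical set of the stabilized $f_-$. Then $de_1=\mu_1$ on $Y$. Let $Y_0=\hL\cap\{r\leq r_--1\}$, and choose $e_2:X\to\rr^{N_2}$ to vanish on $Y_0$ and to be an injective immersion on $X\setminus Y_0$. The map $e=(\pi,e_1,e_2)$ is an embedding.

Stabilize $q$ by a form in $u\in\rr^{N_2}$. Using a superscript $\dagger$ for a left inverse, change fiber variables by the two shears
\[
u\mapsto u+de_2\,\mu^\dagger(v,\eta)
\qquad\text{and then}\qquad
\eta\mapsto\eta+(de_1-\mu_1)(de_2)^\dagger u .
\]
The second is well defined because $de_1-\mu_1$ vanishes on a neighborhood of $Y_0$. Both are the identity over $Y_0$, and together they carry $\mu$ to $de$. We may therefore assume that $\mu=de$.

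\emph{The function.} Let $Q$ be the total stabilizing form used above, and let $f=f_-[Q,\phi]$ be as in Lemma~\ref{lem:cutoff}. Along $e(X)$, prescribe the value $z$, the differential $(\rho,y,0)$, and the Hessian $q$. The value and the differential are compatible because $\hL$ is Legendrian, so some function has this $1$-jet. Since $q$ generates $\ell$ with $\mu=de$, the Hessian of that function differs from $q$ by a quadratic form on the normal bundle of $e(X)$, and we correct this difference in a tubular neighborhood.

The prescribed jet is that of $f$ along $e(Y_0)$, so the resulting function may be taken to equal $f$ for $r\leq r_--2$. Its germ generates $\hL$, and $e(X)$ is open in its fiber-critical set. Using a cutoff, glue it to $f$ away from $e(X)$. Finally, shear so that $f$ becomes linear at infinity, and replace $r_-$ by $r_--2$.
\end{proof}

\section{Extending Generating Families over a Cobordism}\label{sec:extend}

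In this section we prove Theorem~\ref{thm:extend}. The unwanted set $J$ can be eliminated at the price of replacing $\hL$ by two copies that are close together over the middle of the cobordism. Because $L$ is embedded, the copies can be pulled apart by a Legendrian isotopy. The upper copy can then be cut away. Subsection~\ref{ssec:doubles} states three lemmas that make this precise and deduces the theorem, and Subsection~\ref{ssec:lemmas} proves the lemmas.

Assume that $o(L,f_-)=0$, and take $f=\eta_1+f^c$, $F$, $\Sigma$, and $J$ from Proposition~\ref{prop:germ}. Let $\zeta$ be an upper bound for $|z|$ on $\hL$, and set $c=\zeta+1$ and $r_0=r_--3$.

\subsection{Separating a Doubled Cobordism}\label{ssec:doubles}

\begin{defn}
A \textbf{profile} with plateau $\Omega$ is a smooth function $\sigma:\rr\to\rr$ such that:
\begin{enumerate}
\item $\sigma>0$ on $(r_0-2,r_++2)$, and $\sigma<0$ outside the closure of this interval;
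\item $\sigma'>0$ on $[r_0-2,r_0-1)$, $\sigma=\Omega$ on $[r_0-1,r_0+1]$, and $\sigma'<0$ on $(r_0+1,r_++2]$;
\item on $[r_-,r_+]$, $\sigma$ is a constant multiple of $e^{-2r/3}$.
\end{enumerate}
The \textbf{double} $D_\sigma$ is the image of $\{(P,w)\in\hL\times\rr:w^2=\sigma(r)\}$ under the map that adds $-2w^3$ to the $z$ coordinate of $P$ and $-3\sigma'(r)w$ to its $\rho$ coordinate.
\end{defn}

The profiles with a given plateau form a convex set. Where $\sigma>0$, the double is the union of $\hL-2\sigma^{3/2}$ and $\hL+2\sigma^{3/2}$, and the two copies join in cusps at the zeros of $\sigma$.

\begin{lem}\label{lem:embedded}
If $4\Omega^{3/2}>2\zeta$, then $D_\sigma$ is a compact embedded Legendrian for every profile $\sigma$ with plateau $\Omega$.
\end{lem}

\begin{lem}\label{lem:thin}
There is an $\epsilon>0$ with the following property. If a profile $\sigma$ satisfies $\sigma\leq\epsilon$ for $r\geq r_-$ and $D_\sigma$ is embedded, then for every sufficiently large $R$, the double $D_\sigma$ has a standard generating family
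\[
G=\eta_1+w^3-3\sigma(r)w+G^c
\]
with $G^c=\beta(|w|/R)f^c$ for $r_0-1\leq r\leq r_0+1$.
\end{lem}

The last lemma describes how to remove the upper copy over the plateau.

\begin{lem}\label{lem:cap}
The following holds for all $\Omega$ larger than a constant that depends only on $f$ and $c$. Let $Q(u)=\sum\pm u_i^2$, in any number of variables. For sufficiently large $R$ and $R'$, set
\begin{gather*}
p=w^3-3\Omega w+2\Omega^{3/2}+Q(u),\qquad \phi_0=\beta(|w|/R)\beta(|u|/R'),\\
H_0=\eta_1+p+\phi_0f^c .
\end{gather*}
Then there is a standard generating family $K$ for $\leg_-$ such that:
\begin{enumerate}
\item $K-H_0$ has compact support and vanishes on $\{H_0\leq c+1\}$;
\item $K$ has no fiber-critical points in $\{H_0\geq c\}$;
\item a path of standard generating families for $\leg_-$ joins $K$ to a family equivalent to $f$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:extend}]
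The vanishing of the obstruction is necessary by Lemma~\ref{lem:necessary}. We prove that it is sufficient in three steps.

\emph{Step 1: Separating the copies.} Choose $\Omega$ large enough for Lemmas~\ref{lem:embedded} and \ref{lem:cap}, and so large that there is a profile $\sigma_1$ with plateau $\Omega$ satisfying
\[
4\sigma_1^{3/2}>2\zeta+2\quad\text{on } I=[r_0,r_++1].
\]
Choose a second profile $\sigma_0$ that agrees with $\sigma_1$ for $r\leq r_0+1$ and is at most $\epsilon$ for $r\geq r_-$. By Lemma~\ref{lem:embedded}, the doubles of the profiles $(1-\lambda)\sigma_0+\lambda\sigma_1$ form a Legendrian isotopy. It is constant over $\{r<r_0+1\}$.

Lemma~\ref{lem:thin} gives a generating family for $D_{\sigma_0}$, and Proposition~\ref{prop:persist} extends a stabilization of it to a path $G_\lambda$ along the isotopy. In these two steps, take the cutoff radii large enough for Lemma~\ref{lem:cap}. Let $\lambda(r)$ pass from $0$ to $1$ within a compact subinterval of $(r_0,r_0+1)$. By Lemma~\ref{lem:reparam}, $G_{\lambda(r)}$ generates $D_{\sigma_1}$. Over $I\times M$, the function
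\[
H=G_{\lambda(r)}+2\sigma_1^{3/2}
\]
therefore generates $\hL\cup(\hL+4\sigma_1^{3/2})$. The first copy lies in $\{z\leq c-1\}$, and the second lies in $\{z>c+1\}$. For $r$ near $r_0$, the function $H$ equals the function $H_0$ of Lemma~\ref{lem:cap}. After a shear that is the identity near $r_0$, we may assume that $H-H_0$ has compact support over all of $I\times M$.

\emph{Step 2: Discarding the upper copy.} Let $\psi$ be a function supported in $(c-1,c+1)$ that equals $1$ near $c$, and let $\nabla H$ denote the fiberwise gradient. The vector field
\[
\partial_r-\psi(H)\,(\partial_rH)\,\frac{\nabla H}{|\nabla H|^2}
\]
is smooth, its vertical part has compact support, and it preserves $H$ near the level $c$. Flowing from the slice $r=r_0$ defines a fiber-preserving diffeomorphism $\Phi$ over $I\times M$, equal to the identity near $r=r_0$ and outside a compact set. We have $H\circ\Phi=H_0$ near $\{H_0=c\}$, and $\{H\circ\Phi\leq c\}=\{H_0\leq c\}$. Define
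\[
F_1=\begin{cases}H\circ\Phi&\text{on }\{H_0\leq c\},\\ K&\text{on }\{H_0\geq c\}.\end{cases}
\]
By Lemma~\ref{lem:cap}(1), $F_1$ is smooth and standard, and it equals $K$ for $r$ near $r_0$. By Lemma~\ref{lem:cap}(2), its fiber-critical points are exactly those of $H\circ\Phi$ below the level $c$. Hence $F_1$ generates $\hL$ over $I\times M$.

\emph{Step 3: Adjusting the ends.} Using Lemma~\ref{lem:reparam}, spread the path of Lemma~\ref{lem:cap}(3) over $[r_0-1,r_0]$, and extend constantly in $r$ to the left. At the other end, $\hL$ is a product over $[r_+,r_++1]$, so the slices $F_1(r,\cdot)$ form a path of generating families for $\leg_+$. By Lemma~\ref{lem:reparam} again, we may reparametrize this path to be eventually constant.

A final shear produces a generating family $\widehat F$ for $\hL$ that is linear at infinity on each slice. It equals some $f'_-\sim f_-$ for $r\ll0$ and some $f_+$ for $r\gg0$. The function $t\widehat F(\log t,x,\eta)$ is the required generating family for $\theta(L)$.
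\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:embedded}, \ref{lem:thin}, and \ref{lem:cap}}\label{ssec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:embedded}]
The defining map is clearly a Legendrian immersion where $w\neq0$. Where $w=0$, it is an immersion because $\hL$ is a product there and $\sigma'\neq0$.

Suppose that $(P,w)$ and $(P',w')$ have the same image. They have the same $r$ coordinate, so $w'=\pm w$, and if $w'=w$ then $P=P'$. It remains to exclude $w'=-w\neq0$.

If $r\notin[r_-,r_+]$, then $\rho=0$ on $\hL$, so comparing $\rho$ coordinates gives $\sigma'(r)=0$. Hence $\sigma(r)=\Omega$, and the $z$ coordinates of $P$ and $P'$ differ by $4\Omega^{3/2}>2\zeta$, which is impossible. If $r\in[r_-,r_+]$, then $3\sigma'=-2\sigma$, so $-2w^3-3\sigma'w=0$. The defining map thus preserves $z+\rho$, and (\ref{eqn:embedded}) gives $P=P'$. Comparing $z$ coordinates then gives $w=0$, a contradiction.
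\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Choose a compactly supported function $\kappa(r,x,\eta)\geq0$ that equals $1$ near $J$ and vanishes near $\Sigma$ and for $r\leq r_-$. Over $\{r\leq r_++2\}$, the support of $\partial_\eta\kappa$ is a compact set on which $\partial_\eta F\neq0$. Choose $\epsilon<1$ so that
\begin{equation}\label{eqn:small}
3\sqrt\epsilon\,|\partial_\eta\kappa|<|\partial_\eta F|
\end{equation}
on that set. Let $\chi(r)\geq0$ be compactly supported and equal to $1$ on $[r_0-2,r_++2]$, and define
\[
G=\eta_1+w^3-3\sigma(r)w+\chi(r)\beta(|w|/R)\,(F^c+3\kappa w).
\]
This function is standard and has the stated form over the plateau.

For large $R$, we have $\partial_wG>0$ on $\{|w|\geq R\}$, since the term $3w^2$ dominates. We also have $\partial_wG>0$ where $|w|\leq R$ and $\sigma<0$. In the remaining region, the fiber-critical equations are
\[
w^2=\sigma-\kappa,\qquad \partial_\eta F+3w\,\partial_\eta\kappa=0 .
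\]
On the support of $\partial_\eta\kappa$, the first equation gives $|w|\leq\sqrt\epsilon$, and then (\ref{eqn:small}) contradicts the second. Thus $\partial_\eta F=0$. The point does not lie over $J$, since $\sigma-\kappa<0$ there. It therefore lies over $\Sigma$, near which $G=F+w^3-3\sigma w$. This germ generates $D_\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cap}]
Put $m=\sup|f^c|$ and $\nu=\sqrt m+1$, and assume that $\sqrt\Omega>2\nu$. Write $\xi=(w,u)$. The function $p$ has two critical points, $\xi_-=(\sqrt\Omega,0)$ and $\xi_+=(-\sqrt\Omega,0)$. With $\delta$ measuring $w$ from the relevant critical point, we have
\[
p=3\sqrt\Omega\,\delta^2+\delta^3+Q \ \text{ at }\xi_-,
\qquad
p=4\Omega^{3/2}-3\sqrt\Omega\,\delta^2+\delta^3+Q\ \text{ at }\xi_+ .
\]
The balls of radius $2\nu$ about $\xi_\pm$ are disjoint, and $|dp|\geq2|\xi-\xi_\pm|$ on them. Set $\phi_\pm=\beta(|\xi-\xi_\pm|/\nu)$. Wherever $d\phi_\pm\neq0$, we have
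\[
|dp|\geq2\nu>2m/\nu\geq m|d\phi_\pm|.
\]
For large $R$ and $R'$, the function $\phi_0$ equals $1$ on both balls, and $|dp|>m|d\phi_0|$ wherever $d\phi_0\neq0$. By Lemma~\ref{lem:cutoff},
\[
K=f[p,\phi_0-\phi_+]
\]
is a standard generating family for $\leg_-$.

The fiber-critical points of $K$ have $\xi=\xi_-$, and at these points $H_0=f\leq\zeta<c$. This proves (2).

The difference $H_0-K=\phi_+f^c$ has compact support, and on that support
\[
H_0=f+p\geq4\Omega^{3/2}-12\nu^2\sqrt\Omega-8\nu^3-4\nu^2-\sup_{\supp f^c}|f| .
\]
The right side exceeds $c+1$ for large $\Omega$, independently of $Q$. This proves (1).

For (3), first interpolate linearly from $\phi_0-\phi_+$ to $\phi_-$. Then deform $p$ through the functions $3\sqrt\Omega\,\delta^2+\lambda\delta^3+Q$, with $\lambda$ decreasing from $1$ to $0$. The bound $|dp|\geq2|\xi-\xi_-|$ persists on $\supp\phi_-$, so the hypotheses of Lemma~\ref{lem:cutoff} hold throughout. At the end of the path $p$ is quadratic, so the last family is equivalent to $f$.
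\end{proof}

\section{Legendrian Spheres and Diophantine Equations}\label{sec:diophantine}

We prove Theorem~\ref{thm:diophantine} by passing from polynomials to chain complexes, and from chain complexes to fronts.

\begin{defn}
A \textbf{pattern} $\mathcal P$ consists of a finite set $S=S_0\sqcup S_1\sqcup S_2$ and disjoint subsets $\mathcal Z$ and $\mathcal U$ of $(S_2\times S_1)\cup(S_1\times S_0)$, such that the graph with vertex set $S$ and edge set $\mathcal U$ is a tree. A \textbf{solution} is a collection of integers $d(a,b)$ and $d(b,c)$, for $a\in S_2$, $b\in S_1$, and $c\in S_0$, that vanish on $\mathcal Z$, equal $\pm1$ on $\mathcal U$, and satisfy
\begin{equation}\label{eqn:dd}
\sum_{b\in S_1}d(a,b)\,d(b,c)=0\quad\text{for all $a$ and $c$.}
\end{equation}
\end{defn}

The theorem follows at once from the next two propositions.

\begin{prop}\label{prop:pattern}
From an integer polynomial $P$, one can compute a pattern that has a solution if and only if $P$ has an integer zero.
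\end{prop}

\begin{prop}\label{prop:front}
Let $n\geq3$. From a pattern $\mathcal P$, one can construct a Legendrian sphere $\leg_{\mathcal P}\subset J^1\rr^n$ that has a linear-at-infinity generating family if and only if $\mathcal P$ has a solution.
\end{prop}

\subsection{From Polynomials to Patterns}

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
By introducing new variables, rewrite $P=0$ as a system in variables $x_0,x_1,x_2,\dots$ consisting of $x_0=0$, $x_1=1$, and equations of the forms $x_i+x_j=x_k$ and $x_ix_j=x_k$.

We encode this system by points, which are vectors in $\zz^3$, and lines, which are covectors. Incidence means that the pairing vanishes. The entries are indexed by $0,1,2$. Each entry is prescribed to be $0$, prescribed to be $\pm1$, or left free, which we denote by $*$.

There are two special points, $X_1=(\pm1,\pm1,0)$ and $I=(0,\pm1,\pm1)$. The other points are $X_0=(\pm1,0,0)$, the points $X_i=(\pm1,*,0)$ for $i\geq2$, and auxiliary points $(\pm1,*,*)$. Lines are vertical, of the form $(*,\pm1,0)$, or non-vertical, of the form $(*,*,\pm1)$. A horizontal line has the form $(*,0,\pm1)$.

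By changing the signs of coordinates and of individual vectors, we may assume that $X_1=(1,1,0)$, that $I=(0,1,1)$, and that every point other than $I$ is an affine point $(1,x,y)$. Write $X_i=(1,x_i,0)$. A non-vertical line is then the graph of an affine function with integer coefficients, and it passes through $I$ exactly when its slope is $1$.

Introduce a non-vertical line $\Delta$ through $X_0$ and $I$, which must be $y=x$. For each $i$, introduce a vertical line $V_i$ through $X_i$, a point on both $V_i$ and $\Delta$, and a horizontal line $H_i$ through that point. These lines must be $x=x_i$ and $y=x_i$. The equations are encoded as follows:
\begin{enumerate}
\item For $x_i+x_j=x_k$, introduce a non-vertical line through $X_i$ and $I$, and a point on this line, on $V_k$, and on $H_j$.
\item For $x_ix_j=x_k$, introduce a point on $V_1$ and $H_i$, a non-vertical line through it and $X_0$, and a point on this line, on $V_j$, and on $H_k$.
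\end{enumerate}
The line in (1) is $y=x-x_i$, and the line in (2) is $y=x_ix$. Hence the configuration can be realized if and only if the system has an integer solution.

Let $S_2$ be the set of points and $S_0$ the set of lines. Let $S_1$ consist of the indices $0,1,2$, together with one element $b_{ac}$ for each pair $(a,c)$ that is not required to be incident. The prescriptions above specify $\mathcal Z$ and $\mathcal U$ on the pairs involving $0,1,2$. Leave $(a,b_{ac})$ free, put $(b_{ac},c)$ in $\mathcal U$, and put all other pairs involving $b_{ac}$ in $\mathcal Z$. For a required incidence, (\ref{eqn:dd}) expresses exactly that incidence. For any other pair, it merely determines $d(a,b_{ac})$.

Finally, $\mathcal U$ is a tree. The point $X_1$ joins $0$ to $1$, and $I$ joins $1$ to $2$. Every other point or line is joined to exactly one of $0,1,2$, and each $b_{ac}$ is a leaf.
\end{proof}

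\subsection{From Patterns to Fronts}\label{ssec:front}

The front of $\leg_{\mathcal P}$ has two sheets, $z=g_i(x)$ and $z=g_{i'}(x)$, for each $i\in S$. We build it in three stages.

\emph{The sheets over the unit ball.} Let $E$ consist of $\mathcal Z\cup\mathcal U$ together with all ordered pairs of distinct elements of $S_1$. Form a graph with two vertices $i^-$ and $i^+$ for each $i\in S$. For each $(i,j)\in E$, join $i^-$ to $j^+$ by an edge with midpoint $x_{ij}$. For each $b\in S_1$, join $b^-$ to $b^+$ by an edge $\gamma_b$. Since $n\geq3$, this graph embeds in the open unit ball. Let $T_i^\pm$ be the tree formed by $i^\pm$ and the half-edges that join it to midpoints $x_{ij}$ or $x_{ji}$.

Choose functions $\psi_i^\pm$ with values in $[0,1]$, equal to $1$ near $T_i^\pm$, and supported so close to these trees that two supports meet only if the trees do. Arrange that along $\gamma_b$, the function $\psi_b^+-\psi_b^-$ is non-decreasing and all the other functions $\psi_i^\pm$ vanish. For $i\in S_k$, choose a constant $h_i\in(10k-1,10k+1)$, and set
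\[
g_i=h_i+3\psi_i^+-3\psi_i^-,\qquad g_{i'}=h_i+30 .
\]
For generic distinct constants $h_i$, any two sheets meet transversally, and so do their restrictions to each $\gamma_b$. The sheets of $S_k$ lie between the levels $10k-5$ and $10k+5$. Over $T_i^-$, the sheet $i$ is the only one of these below $10k-\frac32$. Over $T_i^+$, it is the only one above $10k+\frac32$.

\emph{The tests.} For each $(i,j)\in\mathcal Z\cup\mathcal U$, choose a small ball $D_{ij}$ about $x_{ij}$ on which all the functions are constant. If $j\in S_k$, then over $D_{ij}$ the slab
\begin{equation}\label{eqn:slab}
10k+\tfrac32\leq z\leq10k+\tfrac{17}2
\end{equation}
contains only the sheets $i$ and $j$, with $i$ on top. Inside this slab, make the following rotationally symmetric change over the interior of $D_{ij}$:
\begin{enumerate}
\item If $(i,j)\in\mathcal Z$, push the sheet $i$ down so that it crosses the sheet $j$ transversally along one sphere.
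\item If $(i,j)\in\mathcal U$, delete both sheets over a smaller ball and join them along a sphere of cusps.
\end{enumerate}

\emph{Closing up.} Over $1\leq|x|\leq2$, interpolate the heights linearly, using a common radial parameter, to constants in a new order. In the new order, $S_0$ lies below $S_1$, which lies below $S_2$, and each $i'$ lies immediately above $i$. Over $2\leq|x|\leq3$, join each pair $i,i'$ along a sphere of cusps.

This front defines an embedded Legendrian $\leg_{\mathcal P}$. Without the tests from $\mathcal U$, it would consist of one sphere for each element of $S$. Each of those tests performs a connected sum, and $\mathcal U$ is a tree, so $\leg_{\mathcal P}$ is a sphere.

\subsection{Proof of Proposition~\ref{prop:front}}

\begin{lem}
If $\leg_{\mathcal P}$ has a linear-at-infinity generating family, then $\mathcal P$ has a solution.
\end{lem}

\begin{proof}
Let $f$ be the generating family. For regular values $u<v$ of $f_x=f(x,\cdot)$, let
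\[
H(x;u,v)=H_*(\{f_x\leq v\},\{f_x\leq u\};\zz).
\]
Since $f$ is linear at infinity, these groups form a local system over the space of such triples $(x,u,v)$, compatibly with the exact sequences of triples. Away from the cusps, $f_x$ is a Morse function with one critical point for each sheet.

Let $D^\circ$ be the unit ball with the interiors of the balls $D_{ij}$ removed. It is simply connected because $n\geq3$. Over $D^\circ$, the groups $V_k=H(x;10k-5,10k+5)$ are therefore constant. The connecting homomorphisms $\partial:V_2\to V_1$ and $\partial:V_1\to V_0$ satisfy $\partial^2=0$.

Let $i\in S_k$. Over the tree $T_i^-\cap D^\circ$, a generator of $H(x;10k-5,10k-\frac32)\simeq\zz$ maps to an element $e_i\in V_k$. Over the tree $T_i^+\cap D^\circ$, projection to $H(x;10k+\frac32,10k+5)\simeq\zz$ defines a homomorphism $e_i^*:V_k\to\zz$.

We claim that, after adjusting signs, the $e_b$ and $e_b^*$ with $b\in S_1$ are dual bases. For distinct $b_1,b_2\in S_1$, evaluating at $x_{b_1b_2}$ shows that $e_{b_2}^*(e_{b_1})=0$.

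Next, travel along $\gamma_b$, where the sheet $b$ rises through the other sheets of $S_1$ one at a time. The generator defining $e_b$ is carried to a class in $H(x;5,g_b+\epsilon)$. We check that this class always projects to a generator of $H(x;g_b-\epsilon,g_b+\epsilon)$. Only a crossing with another sheet $b_1$ could change this. At a crossing, the two critical points have the same value, so a thin window containing both has homology $\zz_b\oplus\zz_{b_1}$. Just before the crossing, our class projects to a generator of $\zz_b$. Just after it, projection to the window of the sheet $b$ is the projection onto $\zz_b$. At the end of $\gamma_b$, we conclude that $e_b^*(e_b)=\pm1$.

Thus the $e_b^*$ map $V_1$ onto $\zz^{S_1}$. By Morse theory, $V_1$ is a subquotient of $\zz^{S_1}$, so this map is an isomorphism, which proves the claim.

Define $d(i,j)=e_j^*(\partial e_i)$. Then (\ref{eqn:dd}) follows from $\partial^2=0$. Now let $(i,j)\in\mathcal Z\cup\mathcal U$. Over $\partial D_{ij}$, the integer $d(i,j)$ is, up to sign, the connecting homomorphism $\zz\to\zz$ between the two critical points in the slab (\ref{eqn:slab}). The homology of this slab is constant over $D_{ij}$. If $(i,j)\in\mathcal U$, the slab has no critical points over the center, so its homology vanishes and $d(i,j)=\pm1$. If $(i,j)\in\mathcal Z$, the two critical points have the same value at some point of $D_{ij}$, so the homology has rank two and $d(i,j)=0$.
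\end{proof}

For the converse, we use the following classical facts about Morse functions on $\rr^N$ that equal $\eta_1$ outside a compact set. We take $N=12$ and all indices between $4$ and $7$, so that regular level sets are simply connected.
\begin{enumerate}
\item[(M1)] Any based acyclic complex over $\zz$ in these degrees is the Morse complex of such a function and a Morse--Smale gradient-like field. The field may be chosen so that the number of trajectories between critical points of consecutive indices is the absolute value of the corresponding coefficient. To see this, create cancelling pairs, change bases by handle slides, and apply the Whitney trick \cite[\S\S6--8]{milnor}.
\item[(M2)] Keeping the gradient-like field, and changing the function only by a constant near each critical point, one may prescribe any critical values that decrease along the descending trajectories \cite[\S4]{milnor}.
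\item[(M3)] Two critical points of consecutive indices that are adjacent in height and joined by a single transverse trajectory can be cancelled by a path of functions with one generic death. The path is supported in any slab containing the two points \cite{cerf,laudenbach}.
\item[(M4)] A function without critical points can be joined to $\eta_1$ through such functions. This is Cerf's pseudoisotopy theorem \cite{cerf}.
\end{enumerate}

\begin{lem}
If $\mathcal P$ has a solution, then $\leg_{\mathcal P}$ has a linear-at-infinity generating family.
\end{lem}

\begin{proof}
Regard the solution as a differential $d$ on $\zz^S$. For $i\in S_k$, give $i$ degree $k+4$ and $i'$ degree $k+5$, and set
\[
\partial i=di,\qquad\partial i'=i-(di)'.
\]
This complex is acyclic. Let $f_0$ and a gradient-like field realize it as in (M1), and write $S_k'$ for the primed copy of $S_k$.

The trajectories between consecutive indices run from $i'$ to $i$ and, when $d(i,j)\neq0$, from $i$ to $j$ and from $i'$ to $j'$. All other trajectories lower the index by at least two. They run from $S_2$ or $S_1'$ to $S_0$, or from $S_2'$ to $S_0$, $S_1$, or $S_0'$. The heights chosen in Subsection~\ref{ssec:front} decrease along all of these trajectories. This is so over the unit ball, before the tests from $\mathcal U$ are made, because $d$ vanishes on $\mathcal Z$. It is so for the order at $|x|=2$, and hence also along the linear interpolation.

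By (M2), for each $x$ with $|x|\leq2$, there is a function with the given gradient-like field and with critical values $g_i(x)$ and $g_{i'}(x)$. These functions form a convex set, and small changes in the critical values can be made with bump functions. A partition of unity therefore produces a smooth family $f_x$. We may take it to be constant near $|x|=2$ and on each $D_{ij}$ with $(i,j)\in\mathcal U$.

On such a ball $D_{ij}$, the critical points $i$ and $j$ are adjacent in height and are joined by one trajectory. Cancel them by (M3) within the slab (\ref{eqn:slab}), running the path radially inward. Near $|x|=2$, each pair $i',i$ is adjacent in height and joined by one trajectory. Cancel these pairs in disjoint slabs, running the paths radially outward. Then use (M4) to reach $\eta_1$.

The result is a linear-at-infinity generating family. Its front differs from that of $\leg_{\mathcal P}$ only in the shapes of the rotationally symmetric cusps, each of which lies alone in its slab. The two Legendrians are therefore isotopic, and Proposition~\ref{prop:persist} completes the proof.
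\end{proof}

\section{Examples and Applications}\label{sec:examples}

We finish by deriving Corollaries~\ref{cor:concordance} and \ref{cor:maslov}.

\subsection{Concordances}

\begin{proof}[Proof of Corollary~\ref{cor:concordance}]
A concordance $L$ deformation retracts onto its negative end. Hence $e^r\alpha|_L$ has a primitive that vanishes on that end, and by Remark~\ref{rem:exact} we may assume that $L$ is exact. The group $[L/\leg_-,U/O]$ is trivial, so Theorem~\ref{thm:extend} makes $L$ gf-compatible, with a generating family equivalent to $f_-$ at the negative end. Generating family cohomology is invariant under equivalence, and a gf-compatible concordance induces an isomorphism on it \cite[Corollary 1.3]{st}.
\end{proof}

\subsection{Low Dimensions}

Recall that $\pi_1(U/O)\simeq\zz$ is detected by the Maslov class, and that $\pi_2(U/O)\simeq\zz_2$ maps isomorphically to $\pi_2(BO)$. When $M=\rr^n$, the composition of the stable Gauss map with $U/O\to BO$ classifies $TL$.

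\begin{proof}[Proof of Corollary~\ref{cor:maslov}, parts (1) and (2)]
A Legendrian knot has a linear-at-infinity generating family if and only if it has a graded normal ruling \cite{cp,fr}, and this holds if and only if it has a graded augmentation \cite{fuchs,fi,sabloff}. The conditions in (1) are necessary by these facts and Lemma~\ref{lem:necessary}.

Conversely, since $L$ is connected and has a non-empty positive end, $L/\leg_-$ has the homotopy type of a graph. Thus $[L/\leg_-,U/O]=H^1(L,\leg_-;\zz)$. This group injects into $H^1(L;\zz)$ because $\leg_-$ is connected, and the image of $o(L,f_-)$ is the Maslov class. Theorem~\ref{thm:extend} now gives (1).

In (2), the filling has the homotopy type of a complex of dimension at most two. As its Maslov class vanishes, $L$ is orientable, and its Gauss map is null-homotopic if and only if $w_2(L)=0$. Orientable manifolds of dimension at most three are spin, so Theorem~\ref{thm:extend} applies.
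\end{proof}

\subsection{Fillings without Generating Families}

\begin{proof}[Proof of Corollary~\ref{cor:maslov}, part (3)]
The manifold $S^3\times T^{n-3}$ is parallelizable. Twist a trivialization of its complexified tangent bundle by the projection to $S^3$ followed by a generator of $\pi_3(U(n))$. By the $h$-principle for Legendrian immersions \cite{em} and general position, this trivialization is realized by an embedded Legendrian $\leg\subset J^1\rr^n$. The Maslov class of $\leg$ vanishes. Its stable Gauss map is essential, because $\pi_3(U)\to\pi_3(U/O)\simeq\zz_2$ is onto.

Let $\Gamma$ be a properly embedded curve in the $(r,u)$-plane whose two ends are horizontal rays going to $r=+\infty$. Choose it so that $|u|$ is less than half the length of the shortest Reeb chord of $\leg$. Then
\[
L=\{(r,x,y,z+u):(x,y,z)\in\leg,\ (r,u)\in\Gamma\}
\]
is an embedded Lagrangian filling of two parallel copies of $\leg$. On $L$, we have $e^r\alpha=e^r\,du$, so $L$ can be made exact by Remark~\ref{rem:exact}. It is diffeomorphic to $\leg\times\rr$, and it is spin with vanishing Maslov class. Its Gauss map restricts to that of $\leg$ on either end, so $L$ has no generating family.
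\end{proof}

\end{document}
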